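\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\AAA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\inte}{int}

\title{Motion of discrete interfaces through arbitrary periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the minimizing movements of every connected, periodic, finite-range ferromagnetic lattice energy homogenize in the critical regime, where the time step is proportional to the lattice spacing. This holds in every dimension, for bounded initial sets of any shape and for any choice of minimizers. The whole family converges to a level-set motion with the semigroup and comparison properties. In the plane, the velocity of a side is the rotation number of a finite-dimensional minimization scheme. The proof compares two discrete motions with unrelated lattice spacings, by induction on the dimension of the faces of the Wulff shape.
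\end{abstract}

\section{Introduction}
The scheme of Almgren, Taylor and Wang \cite{ATW} builds a curvature-driven motion in discrete time. Given a time step $\tau$, the set $A_k$ minimizes
\[
A\mapsto {\rm Per}(A)+\frac1\tau\int_{A\triangle A_{k-1}}\dist(x,\partial A_{k-1})\,dx ,
\]
and $\tau$ is then sent to $0$. For a crystalline perimeter in the plane the limit is motion by crystalline curvature \cite{AT}, a flow now known to be well posed in all dimensions \cite{GP2,CMNP}.

Braides, Gelli and Novaga \cite{BGN} replaced the perimeter by the nearest-neighbour ferromagnetic energy on $\e\ZZ^2$, and let $\e$ and $\tau$ vanish together. This is the model case of a minimizing movement along a sequence of energies \cite{B}. Three regimes appear:

(i) if $\tau\ll\e$, nothing moves;

(ii) if $\e\ll\tau$, one recovers the crystalline flow of the $\Gamma$-limit;

(iii) if $\tau/\e\to\gamma\in(0,\infty)$, a side of length $L$ moves with velocity $\gamma^{-1}\lfloor2\gamma/L\rfloor$.

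In the critical regime (iii) the $\Gamma$-limit does not determine the motion. Braides and Scilla \cite{BSc} showed that periodic inclusions which are invisible in the $\Gamma$-limit change both the velocity and the pinning threshold. Effective laws have since been found for low-contrast media \cite{Sc1,Ruf}, for the triangular lattice \cite{Sc2}, and for weak inclusions, which leave mushy layers behind the interface \cite{BS}; see the monograph \cite{Book}. These results are planar. Each treats special coefficients and rests on showing that minimizers are rectangles or similar explicit shapes. Chambolle, De Gennaro and Morini \cite{CDM} treat all dimensions and all initial sets, but for translation-invariant interactions and with a modified distance designed to remove the lattice effects. To our knowledge it was not known, even in the plane, whether the original scheme has a limit at all in a general periodic medium.

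In this paper we prove that it does, in every dimension (Theorem \ref{main}), and we compute the velocity of a side for every planar medium (Theorem \ref{plane}).

The difficulty is that the limit equation is not known in advance. A facet advances by a bounded number of atomic layers per step, and different layers have different step energies, of which the $\Gamma$-limit retains only the sum. We therefore compare two discrete motions with each other. When their limits touch along a facet, they can be compared through a cell problem, provided that both are flat there \emph{at the atomic scale}. To obtain this flatness we double the variables, using as a penalty the logarithmic barrier of the corresponding face of the Wulff shape. Either the contact has bounded slope in atomic units, or it produces a new contact on a face of lower dimension.

The cell formula for the surface tension and its dual form are due to Chambolle and Kreutz \cite{CK}. The use of shifts to flatten a macroscopic contact (Lemma \ref{contact}) comes from Giga and Giga \cite{GG} and Giga and Po\v z\'ar \cite{GP1}. The logarithmic barrier and its local norms are borrowed from interior-point methods \cite{NN}.

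\section{Discrete setting and statement of the results}
Let $d\ge2$ and let $X\subset\RR^d$ be nonempty and locally finite, with $X+\ZZ^d=X$. Let $\beta_{ij}=\beta_{ji}\ge0$, $i,j\in X$, be $\ZZ^d$-periodic coefficients which vanish when $|i-j|$ is large. The pairs with $\beta_{ij}>0$ are the \emph{bonds}, and we assume that they connect $X$. Fix any norm on $\RR^d$ and let $\sd_I(i)=\dist(i,I)-\dist(i,X\setminus I)$ be the signed distance in that norm. All other distances are Euclidean. Set
\[
P(I)=\sum_{i\in I,\,j\notin I}\beta_{ij},\qquad F_\e(I)=\e^{d-1}P(I),\qquad D_\e(I,I')=\e^{d+1}\sum_{i\in I\triangle I'}|\sd_{I'}(i)| .
\]
Starting from a finite set $I_0^\e\subset X$, let $I^\e_k$ be any finite minimizer of
\begin{equation}\label{scheme}
I\mapsto F_\e(I)+\frac1\tau D_\e(I,I^\e_{k-1}).
\end{equation}
The empty set remains empty. We assume that $\e\to0$ and $\tau/\e\to\gamma\in(0,\infty)$.

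\begin{theorem}\label{main}
For every nonnegative $u_0\in C_c(\RR^d)$ there is a unique continuous $u\ge0$ on $\RR^d\times[0,\infty)$, with $u(\cdot,0)=u_0$, having the following property. Let $\lambda>0$, and suppose that $\e I_0^\e$ and $\e(X\setminus I_0^\e)$ lie in $o(1)$-neighbourhoods of $\{u_0\ge\lambda\}$ and $\{u_0\le\lambda\}$, respectively. Then, for every choice of minimizers and for $\e$ small,
\begin{align*}
i\in I^\e_{\lfloor t/\tau\rfloor}&\quad\text{whenever $(\e i,t)$ lies in a given compact subset of }\{u>\lambda\},\\
i\notin I^\e_{\lfloor t/\tau\rfloor}&\quad\text{whenever $(\e i,t)$ lies in a given compact subset of }\{u<\lambda\}.
\end{align*}
The maps $u_0\mapsto u(\cdot,t)$ form an order-preserving semigroup, which commutes with translations and with increasing homeomorphisms of $[0,\infty)$.
\end{theorem}

The set $\{u=\lambda\}$ is negligible for all but countably many $\lambda$. For those levels the whole family of discrete motions converges locally in measure to $\{u>\lambda\}$. Exceptional levels do occur: in \cite{BGN}, squares just above the pinning threshold stay still, while those just below it disappear.

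The classes $a\in\AAA=X/\ZZ^d$ are called \emph{types}. After choosing representatives we write sites as $(x,a)$, and call $x\in\ZZ^d$ the \emph{cell} of the site. Up to translations there are finitely many bonds $e$. The bond $e$ joins $(x,e^-)$ to $(x+\xi_e,e^+)$ and has coefficient $\beta_e$. For $p\in\RR^d$ and $\chi\in\RR^\AAA$ put
\begin{equation}\label{phi}
\partial_e(p,\chi)=p\cdot\xi_e+\chi_{e^-}-\chi_{e^+},\qquad \varphi(p)=\min_\chi\sum_e\beta_e|\partial_e(p,\chi)| .
\end{equation}
A vector $(z_e)$ is a \emph{circulation} if $\sum_ez_e(\chi_{e^-}-\chi_{e^+})=0$ for all $\chi$. By connectedness $\varphi$ is a norm, and by linear programming duality it is the support function of the polytope
\[
W=\Big\{\sum_ez_e\xi_e:\ z\text{ is a circulation},\ |z_e|\le\beta_e\Big\}.
\]
This is the Wulff shape of the $\Gamma$-limit of $F_\e$ \cite{CK}.

\begin{theorem}\label{plane}
Let $d=2$ and let $p_1,\dots,p_N$ be the outer unit normals to the sides of $W$. Let $\omega_j:(0,\infty)\to[0,\infty)$ be the functions defined in \eqref{omega}; they are nonincreasing and vanish for large arguments. Let $Q(t)=\{x:p_j\cdot x\le r_j(t)\ \forall j\}$, $0\le t<T$, with $r_j\in C^2$, be polygons whose $N$ sides have positive lengths $L_j(t)$. Let $\lambda>0$.
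\begin{enumerate}
\item[\rm a.] If $\gamma r_j'>-\omega_j((L_j/\gamma)+)$ for all $j,t$, and $u_0<\lambda$ outside $\inte Q(0)$, then $u(\cdot,t)<\lambda$ outside $\inte Q(t)$.
\item[\rm b.] If $\gamma r_j'<-\omega_j(L_j/\gamma)$ for all $j,t$, and $u_0>\lambda$ on $Q(0)$, then $u(\cdot,t)>\lambda$ on $Q(t)$.
\end{enumerate}
\end{theorem}

Thus a side with normal $p_j$ and length $L$ moves inwards with velocity $\gamma^{-1}\omega_j(L/\gamma)$.

\begin{remark}[scope]
The contrast between the coefficients is arbitrary, but they are independent of $\e$. The vanishing weak bonds of \cite{BS} are therefore not covered. For $d\ge3$ we do not give a formula for the velocity.
\end{remark}

Minimizing \eqref{scheme} amounts to minimizing $P(I)+\delta\sum_{i\in I}\sd_{I_{k-1}}(i)$ with $\delta=\e^2/\tau$. Since $\delta(x,k)$ is asymptotic to $(\e x/\gamma,\tau k/\gamma^2)$, we may take $\gamma=1$ and use $\delta(x,k)$ as the macroscopic variable. A \emph{$\delta$-motion} is a sequence of successive minimizers, or the sequence of their complements. A \emph{limit motion} is a Kuratowski limit $A\subset\RR^d\times[0,\infty)$ of the sets
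\[
\{\delta_n(x,k):\text{ the cell $x$ meets }I^n_k\},
\]
where the $I^n$ are $\delta_n$-motions and $\delta_n\to0$. Such limits always exist along subsequences. We write $A(t)$ for the time slices. The core of the paper is the following statement, in which the two sequences of lattice spacings are unrelated.

\begin{theorem}\label{avoid}
If $A$ and $B$ are limit motions and $A(0)$ is bounded, then $\dist(A(t),B(t))\ge\dist(A(0),B(0))$ for all $t\ge0$.
\end{theorem}

\section{Structure of minimizers}
A set $I\subset X$ is \emph{$\theta$-stable} in $U$ if
\[
P(I\setminus S)-P(I)\ge\sum_{i\in S}\theta(i)\quad\text{for all finite }S\subset I\cap U,
\]
where only the bonds touching $S$ are counted. In a $\delta$-motion, $I_k$ is $\delta\sd_{I_{k-1}}$-stable in $X$.

\begin{lemma}\label{structure}
{\rm a.} A finite union of sets which are $\theta$-stable in $U$ is $\theta$-stable in $U$.

{\rm b.} There are $\rho,\theta_0>0$ such that, if $i\in I$ and $I$ is $(-\theta_0)$-stable in $B_\rho(i)$, then $I\cap B_\rho(i)$ contains sites of all types. For $\delta$ small, this conclusion holds at every site of the sets $I_k$, $k\ge1$, of any $\delta$-motion.

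{\rm c.} For every $r>0$ there is $T(r)>0$ such that, for $\delta$ small, $\delta I_k$ lies in the $r$-neighbourhood of $\delta I_{k_0}$ whenever $0\le\delta(k-k_0)\le T(r)$.
\end{lemma}

\begin{proof}
a. Let $I=I'\cup I''$ and $F=I\setminus S$. Add the two submodularity inequalities
\[
P(F)-P(F\cup I')\ge P(F\cap I')-P(I'),\qquad P(F\cup I')-P(I)\ge P((F\cup I')\cap I'')-P(I'').
\]

b. Suppose that a type is missing, and let $N(s)=\#(I\cap B_s(i))$. By connectedness there is a fixed $\rho_0$ such that every site of $I\cap B_{\rho-\rho_0}(i)$ is within distance $\rho_0$ of both ends of a broken bond. Removing $I\cap B_s(i)$, $s\le\rho-\rho_0$, gives
\[
\kappa N(s-\rho_0)\le C\big(N(s+\rho_0)-N(s-\rho_0)\big)+\theta_0N(s+\rho_0)
\]
with fixed $\kappa,C>0$. For $\theta_0=\kappa/2$ the function $N$ grows exponentially, which is impossible if $\rho$ is large.

For small $\delta$, the function $\delta\sd_{I_{k-1}}$ oscillates by less than $\theta_0/2$ in $B_\rho(i)$. If the first case does not apply, it is therefore at most $-\theta_0/2$ there. The stability of $X\setminus I_k$ then gives $\theta_0\#(B_\rho(i)\setminus I_k)\le C\rho^{d-1}$, so no type is missing if $\rho$ is large.

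c. Take a cube of $N^d$ cells, $N=\lfloor r/\delta\rfloor$, and let $Q$ minimize $P(Q)-M\delta\#Q$ among its subsets. For $M=C/r$ the cube has negative energy, so $Q\ne\emptyset$. The set $Q$ is $(-M\delta)$-stable, and so are the sets
\[
Q_j=Q+\{x\in\ZZ^d:|x|_\infty\le2N-jM'\}.
\]
By (b) we can fix $M'=M'(r)$ so that $Q_j$ contains all sites where $\sd_{Q_{j+1}}\le M+1$. Suppose that $I_{k-1}$ misses $Q_j$, and let $S=I_k\cap Q_{j+1}$. Then
\[
\delta(M+1)\#S-\delta M\#S\le P(I_k\setminus S)-P(I_k)+P(Q_{j+1}\setminus S)-P(Q_{j+1})\le0,
\]
by submodularity applied to $I_k$ and $X\setminus Q_{j+1}$. Hence $S=\emptyset$. Since $Q_j$ contains the cube for $jM'\le N$, a site at distance more than $CN$ from $I_{k_0}$ stays outside $I_k$ for $N/M'$ steps. It remains to rename $r$.
\end{proof}

In particular, for a limit motion $A(0)$ is contained in the upper limit of the scaled initial sets, and
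\begin{equation}\label{speed}
A(t)\subset A(s)+\overline B_r\qquad\text{if }0\le t-s<T(r).
\end{equation}

\section{The cell problem on a facet}
Fix $\bar p\ne0$ and a face $G$ of $W$ on which $w\mapsto\bar p\cdot w$ is maximal. The face $G$ may be smaller than the face exposed by $\bar p$. Let $V$ be the space of directions of $G$, write $v=v_V+v^\perp$ for the orthogonal decomposition, and fix $w_G$ in the relative interior of $G$. When $V=\{0\}$, our open sets are $\{0\}$, with empty boundary, and integrals over them are evaluations.

For $p\in V^\perp$ and a vertex $w\notin G$ of $W$ put
\[
s_w(p)=p\cdot(w_G-w),\qquad\sigma(p)=\min_ws_w(p).
\]
Then $p$ exposes $G$ exactly when $\sigma(p)>0$. In that case define
\[
|v|_p=\min\Big\{\sum_w|t_w|s_w(p):\ v-\sum_wt_w(w_G-w)\in V\Big\}.
\]
This is a seminorm with kernel $V$, and $C^{-1}\sigma(p)|v^\perp|\le|v|_p\le C|p||v|$.

Choose $z$ in the relative interior of the set of circulations with $|z_e|\le\beta_e$ and $\sum z_e\xi_e\in G$. Call $e$ \emph{soft} if $|z_e|<\beta_e$ and \emph{hard} otherwise, and set
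\[
\psi_e(s)=\beta_e|s|-z_es\ge0 .
\]
Let $H(p)$ be the set of minimizers in \eqref{phi}. Their oscillation is at most $C|p|$. If $p\in V^\perp$ and $\sigma(p)\ge0$, then $z$ is dual optimal, so $\chi\in H(p)$ if and only if $\psi_e(\partial_e(p,\chi))=0$ for all $e$. This means that $\partial_e(p,\chi)=0$ on soft bonds and $z_e\partial_e(p,\chi)\ge0$ on hard ones. Hence $H(p)$ is convex and is closed under $\vee$, $\wedge$ and the addition of constants. Moreover, there is $\kappa>0$ such that
\begin{equation}\label{margin}
\text{if $\sigma(p)>0$, some $\chi\in H(p)$ has }z_e\partial_e(p,\chi)\ge\kappa\sigma(p)\text{ on all hard bonds.}
\end{equation}
Indeed, a solvable linear program has primal and dual solutions such that, in each complementary pair of inequalities, exactly one is strict \cite{GT}. This gives \eqref{margin} for one fixed $p^*$. For general $p$, add $t$ times that solution to an element of $H(p-tp^*)$, where $t=\sigma(p)/\max_ws_w(p^*)$.

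The soft bonds split $\AAA$ into connected components $\mathcal C$, called \emph{clusters}. A small multiple of a soft cycle can be added to $z$ with either sign. Since $G$ is a face, the displacement along such a cycle lies in $V$. By changing the representatives of the types along spanning trees of the clusters, one can thus arrange that
\begin{equation}\label{soft}
\xi_e\in V\quad\text{for all soft }e.
\end{equation}

Let $O\subset V$ be bounded and open, and let $h:O\to H(\bar p)$ be Lipschitz. The components of $h$ in one cluster differ by constants; let $h_{\mathcal C}$ be one of them. Define
\[
\varphi_{\mathcal C}(q)=\min_\chi\sum_{e\in\mathcal C\text{ soft}}\psi_e(\partial_e(q,\chi))\quad(q\in V),\qquad J(h)=\sum_{\mathcal C}\int_O\varphi_{\mathcal C}(-\nabla h_{\mathcal C}).
\]
The functional $J$ is convex and satisfies $J(h\vee h')+J(h\wedge h')=J(h)+J(h')$. The dissipation is represented by
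\[
\Theta_a(\chi,t)=\sd_{\{(v,b):\ \chi_b-\bar p\cdot v>t\}}(0,a).
\]
This function is locally bounded, nonincreasing in $\chi$, and unchanged if the same constant is added to $\chi$ and $t$. If $m_0$ is the least distance between sites, then $\Theta_a\ge m_0$ for $t\ge\chi_a$ and $\Theta_a\le-m_0$ for $t<\chi_a$.

A Lipschitz function $f:O\to H(\bar p)$ is a \emph{cell subsolution with speed $c$} if
\begin{equation}\label{sub}
J(h)-J(f\vee h)\ge\sum_a\int_{O'}\int_{h_a\wedge f_a}^{f_a}\Theta_a(f,t+c)\,dt\,dy
\end{equation}
for all open $O'\subset O$ and all Lipschitz $h:O'\to H(\bar p)$ such that $h>f$, in all components, outside a compact subset of $O'$. Here $J$ is computed on $O'$. A \emph{cell supersolution} $g$ satisfies, for $h<g$ outside a compact set,
\[
J(h)-J(g\wedge h)\ge-\sum_a\int_{O'}\int_{g_a}^{h_a\vee g_a}\Theta_a(g,t+c)\,dt\,dy .
\]
The speed of a subsolution may always be lowered, and that of a supersolution raised.

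\begin{lemma}\label{cellcomp}
Let $f$ and $g$ be a cell subsolution and supersolution in $O\ne\emptyset$, with speeds $c_1>c_2$ such that $c_1c_2>0$. Then $\max_a(f_a-g_a)$ attains its maximum over $\overline O$ at some point of $\partial O$. In particular $V\neq\{0\}$.
\end{lemma}

\begin{proof}
Suppose not. Then its maximum on some $O'\Subset O$ exceeds its values on $\partial O'$ by at least $2\eta>0$. Decreasing $\eta$ or raising $c_2$, assume that $\eta=c_1-c_2$. For $\mu$ close to $1$ let $g^\mu(y)=g(\mu y)+s$, with $s$ such that $\max_a\max_{\overline{O'}}(f_a-g_a^\mu)=\eta$. Then $f<g^\mu$ near $\partial O'$. By scaling, $g^\mu$ is a supersolution with $\Theta$ replaced by $\mu\Theta$. Test $f$ with $g^\mu$ and $g^\mu$ with $f$, and add. The terms in $J$ cancel, so
\[
0\ge\sum_a\iint_{\{g^\mu_a<t<f_a\}}\big[\Theta_a(f,t+c_1)-\mu\Theta_a(g^\mu,t+c_2)\big]dt\,dy .
\]
The domain of integration has positive measure for some $a$. Since $f\le g^\mu+\eta$, we have $\Theta_a(f,t+c_1)\ge\Theta_a(g^\mu,t+c_2)$. If $c_2>0$ both terms are at least $m_0$, and we choose $\mu<1$. If $c_1<0$ both are at most $-m_0$, and we choose $\mu>1$. In either case the integrand is positive, a contradiction.
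\end{proof}

\section{Profiles of discrete motions}
We now describe a discrete motion near a facet by height functions, measured in lattice units. Let $\Omega\subset V$ be bounded and open. A \emph{subprofile} on $\Omega$, with face $G$, normal $\bar p$ and speed $c$, consists of $\delta_n$-motions $I^n$, scales $\lambda_n\to\infty$ and functions $f_n:\overline\Omega\to\RR$, with $\delta_n\to0$, subject to two conditions.

First, the functions $f_n/\lambda_n$ are equi-Lipschitz and converge to a limit $\bar f$.

Second, for large $n$ every $y\in\Omega$ has a \emph{witness} $(p,x,k)$, where $p\in V^\perp$ and $x$ is a cell meeting $I^n_k$. Uniformly in $y$, the witnesses satisfy
\[
k\to\infty,\qquad p\to\bar p,\qquad\frac{\sigma(p)}{\delta_n\lambda_n}\to+\infty,
\]
and, for each fixed $K$,
\begin{equation}\label{witness}
p\cdot v-cl\le f_n(y+\delta_nv_V)-f_n(y)+o(1)
\end{equation}
whenever the cell $x+v$ meets $I^n_{k+l}$, $|v|_p+|l|\le K$ and $y+\delta_nv_V\in\Omega$.

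We call $(g_n)$ a \emph{superprofile} with data $(G,\bar p,c')$ if $(-g_n)$ is a subprofile with data $(-G,-\bar p,-c')$. Its scales are denoted by $\lambda_n'$ and its limit by $\bar g$. Both notions are preserved when $n$ is replaced by any sequence of indices tending to infinity. The two lemmas below have symmetric versions for superprofiles.

\begin{lemma}\label{profile}
Let $A$ be a limit motion, $(x_0,t_0)\in A$ with $t_0>0$, and let $\bar p$ expose $G$. Let $Z$ be a nonempty compact subset of $A'=\{y\in V:(x_0+y,t_0)\in A\}$. Suppose that, for some $K>0$ and $0<r<t_0$,
\[
\bar p\cdot y-c(t-t_0)\le K(|y^\perp|^2+|t-t_0|^2)
\]
whenever $(x_0+y,t)\in A$ and $\dist(y_V,Z),|y^\perp|,|t-t_0|\le r$. Then $-\dist(\cdot,A')$ is the limit of a subprofile with speed $c$ on $\Omega=\{\dist(\cdot,Z)<r/8\}$.
\end{lemma}

\begin{proof}
Choose $\eta_n\to0$, $\eta_n\ge\delta_n$, such that in the above region the scaled discrete sets and $A$ lie within distance $\eta_n$ of each other. Set $\lambda_n=\sqrt{\eta_n}/\delta_n$ and
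\[
f_n(y')=\delta_n^{-1}\max\big\{\bar p\cdot y-c(t-t_0)-2K(|y^\perp|^2+|t-t_0|^2)-\sqrt{\eta_n}\,|y_V-y'|\big\}.
\]
The maximum is over the points $(x_0+y,t)$ of the scaled discrete set with $\dist(y_V,Z)$, $|y^\perp|$ and $|t-t_0|$ at most $r/2$. Comparison with a point close to the projection of $y'$ on $A'$ shows that maximizers satisfy
\[
K(|y^\perp|^2+|t-t_0|^2)+\sqrt{\eta_n}\,|y_V-y'|\le\sqrt{\eta_n}\dist(y',A')+C\eta_n .
\]
Hence $y^\perp\to0$, $t\to t_0$, $\dist(y_V,A')\to0$ and $f_n/\lambda_n\to-\dist(\cdot,A')$. Take as witness the maximizing cell and time, with $p=\bar p-4Ky^\perp$. Using $(y+\delta_nv,t+\delta_nl)$ as a competitor for $f_n(y'+\delta_nv_V)$ gives \eqref{witness}.
\end{proof}

From now on, limits of functions which are not equicontinuous are $\Gamma$-limits. For functions named $g$ this has the usual meaning, and for functions named $f$ it is applied to $-f$. Such limits exist along subsequences and may take infinite values \cite{DM}.

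\begin{lemma}\label{cell}
Let $(f_n)$ be a subprofile on $\Omega$ with speed $c$. Let $\Omega_1\ni0$ be open, with $y_n+\overline\Omega_1\subset\Omega$. Suppose that $f_n(y_n+\cdot)-f_n(y_n)$ converges on $\overline\Omega_1$ to $\hat f\le C'$. Given $M,\varrho>0$, for every large $\Lambda$ there is a Lipschitz function $f:\overline\Omega_1\to\RR^\AAA$ such that
\begin{equation}\label{fbounds}
f_a(0)\ge-C_1,\qquad f_a(y)\le\max_{y'\in\overline\Omega_1}\big(\hat f(y')-\Lambda|y-y'|\big),
\end{equation}
and $f$ is a cell subsolution, with every speed $c_1<c$, in
\[
O=\{y\in\Omega_1:\ \dist(y,\partial\Omega_1)>\varrho,\ \max_af_a(y)>-M\}.
\]
The constant $C_1$ depends only on the medium and on $\bar p$.
\end{lemma}

\begin{proof}
We drop the index $n$ from $\delta$, $p$ and $I$, and write $D_eU(x)=U(x,e^-)-U(x+\xi_e,e^+)$.

\emph{Step 1: a function with stable level sets.} Take the witnesses at $y_n$, translated to $x=0$, $k=0$. Let $L_n\to\infty$ so slowly that \eqref{witness} holds with $K=L_n$ and all times used below are positive before the translation. Put
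\begin{gather*}
\pi_n(v,l)=p\cdot v-cl-L_n^{-1/2}(|v|_p+|l|)-\Lambda\delta|v_V|,\\
U_n(x,a)=\max\{\pi_n(v-x,l):\ (v,a)\in I_l,\ \delta v_V\in\overline\Omega_1,\ |v|_p+|l|\le L_n\}.
\end{gather*}
We only consider cells with $|x|_p\le L_n^{1/4}$. There $U_n+p\cdot x$ differs by $o(1)$ from a $\Lambda$-Lipschitz function of $\delta x_V$. It is bounded above by \eqref{witness}, and below by Lemma \ref{structure}b applied at the witness. Along a subsequence we therefore have
\[
U_n(x,a)+p\cdot x=f_a(\delta x_V)+o(1)
\]
uniformly, with $f$ satisfying \eqref{fbounds}.

Let $\delta x_V\in O$. For some type $a$ the maximizer satisfies
\[
\Lambda\delta|(v-x)_V|+L_n^{-1/2}(|v-x|_p+|l|)\le C'+M+1 .
\]
If $\Lambda$ is large, Lemma \ref{structure}b provides competitors of all other types near $v$. The same bound then holds for all types, with $C_1$ added on the right. So, on these cells, $\{U_n>t\}$ is the union of the translates $I_l-v$ with
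\[
\pi_n(v,l)>t,\qquad\delta|v_V|\le\varrho/2,\qquad|v|_p+|l|\le L_n/2 .
\]
For each of them, $I_{l-1}-v\subset\{U_n>t+c-L_n^{-1/2}\}$ on the same cells. Apply Lemma \ref{structure}a and the coarea formula, and recall that $z$ is a circulation. We obtain, for large $n$,
\begin{equation}\label{discrete}
\sum_{x,e}\big[\psi_e(D_eU)-\psi_e(D_eU_n)\big]\ge\delta\sum_{x,a}\int_{U(x,a)+p\cdot x}^{U_n(x,a)+p\cdot x}\Theta_a(f(\delta x_V),t+c_1)\,dt .
\end{equation}
This holds for every $U\le U_n$ which differs from $U_n$ by a bounded amount, and only on cells with $|x|_p\le\frac34L_n^{1/4}$ and $\delta x_V$ in a fixed compact subset of $O$.

\emph{Step 2: the competitor.} A change of representatives only adds constants to the components of the functions involved, so we now assume \eqref{soft}. Let $O'\Subset O$ be Jordan measurable, and let $h$ be a smooth $H(\bar p)$-valued function near $\overline{O'}$ with $h>f$ on $\partial O'$. Fix a small $s>0$ and a smooth $\RR^\AAA$-valued function $\vartheta$ such that
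\[
\int_{O'}\sum_{\mathcal C}\sum_{e\in\mathcal C\text{ soft}}\psi_e(\partial_e(-\nabla h_{\mathcal C},\vartheta))\le J(h)+s .
\]
Let $p^s=p-(1-s)\bar p$. For large $n$ we have $s_w(p^s)\ge\frac s2s_w(p)$ for all $w$. Consider all $q\in V^\perp$ with $|q\cdot v|\le\frac s4|v|_p$ for every $v$. They satisfy $\sigma(p^s+q)\ge\frac s4\sigma(p)$. Choose $\chi^q\in H(p^s+q)$ as in \eqref{margin}, with $|\chi^q|\le Cs$. With $\ell_n=L_n^{1/4}/2$, define
\begin{gather*}
b_n(x,a)=\max\Big\{\chi^0_a-p^s\cdot x,\ \sup_q\big(\chi_a^q-(p^s+q)\cdot x\big)-\tfrac s4\ell_n\Big\},\\
h_n(x,a)=(1-s)\big(h_a(\delta x_V)+\delta\vartheta_a(\delta x_V)-\bar p\cdot x\big)+b_n(x,a).
\end{gather*}
Along a subsequence $\chi^0$ converges; put $h^s=(1-s)h+\lim\chi^0$. Then $h_n+p\cdot x=h^s(\delta x_V)+o(1)$ for $|x|_p\le\ell_n-C$. Also, $h_n>U_n$ if $|x|_p\ge\ell_n+C_s$ or if $\delta x_V$ is near $\partial O'$.

Difference constraints are preserved by suprema. Hence $D_eb_n=0$ on soft bonds, and $z_eD_eb_n\ge\kappa s\sigma(p)/4\gg\delta$ on hard ones. It follows that $\psi_e(D_eh_n)=0$ on hard bonds, while on soft bonds
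\[
D_eh_n=(1-s)\,\delta\,\partial_e(-\nabla h_{\mathcal C},\vartheta)+O(\delta^2).
\]

\emph{Step 3: passage to the limit.} Let $\mathcal W_n$ be the set of cells with $\delta x_V\in O'$ and $|x|_p\le\ell_n+C_s+C$. Let $\mathcal W_n'$ be its part where $|x|_p\le\ell_n-C$. The set $\{v\in V^\perp:|v|_p\le1\}$ is convex and contains a fixed ball. Therefore $\#\mathcal W_n'/\#\mathcal W_n\to1$, and the points $\delta x_V$ equidistribute in $O'$.

Use \eqref{discrete} with $U=U_n\wedge h_n$ on $\mathcal W_n$. By submodularity and $\psi_e\ge0$, its left-hand side is at most
\[
\sum_{\mathcal W_n}\sum_e\psi_e(D_eh_n)-\sum_{\mathcal W_n'}\sum_e\psi_e\big(D_e(U_n\vee h_n)\big).
\]
Multiply by $|O'|/(\delta\#\mathcal W_n)$. The first sum has upper limit at most $J(h)+s$. The right-hand side of \eqref{discrete} tends to that of \eqref{sub}, with $h^s$ and $c_1$ in place of $h$ and $c$. So the normalized second sum is bounded. This forces $\psi_e(\partial_e(\bar p,f\vee h^s))=0$ for all $e$, that is, $f\vee h^s\in H(\bar p)$. Choosing $h$ very negative at a given point shows that $f$ takes values in $H(\bar p)$.

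By duality, $\varphi_{\mathcal C}(q)$ is the maximum of $\sum z_e'\,q\cdot\xi_e$ over the circulations $z'$ on the soft bonds of $\mathcal C$ with $|z_e+z'_e|\le\beta_e$. Let $z'(y)$ be a smooth field of such circulations, compactly supported in $O'$. Bound $\psi_e(t)$ from below by $z'_e(\delta x_V)t$ and sum by parts. By \eqref{soft} there are no boundary terms, and the normalized second sum has lower limit at least
\[
\int_{O'}\sum_e(\xi_e\cdot\nabla z'_e)\,(f\vee h^s)_{e^+}=-\int_{O'}\sum_ez'_e\,\xi_e\cdot\nabla(f\vee h^s)_{e^+}.
\]
The supremum over $z'$ is $J(f\vee h^s)$. Letting $s\to0$ and using the lower semicontinuity of $J$ gives \eqref{sub} for smooth $h$. Lipschitz test functions are reached by mollification, since $H(\bar p)$ is convex.
\end{proof}

\section{The descent procedure}
Fix $\bar p$ and $c>c'$. A \emph{lens} on $G$ is a subprofile with speed $c$ and a superprofile with speed $c'$, on the same $\Omega$, such that the set
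\[
Z=\{y\in\overline\Omega:\ \bar f(y)\ge0\ge\bar g(y)\}
\]
is nonempty and does not meet $\partial\Omega$. No relation is assumed between the two motions or between their scales.

Suppose that $\dim G\ge1$, and let $\Pi\subset V$ be a translate of a dilate of $G$. Write $\Pi=\bigcap_j\{\ell_j\ge0\}$, with one affine function $\ell_j$ for each facet. Its \emph{barrier} is $\Phi=-\sum_j\log\ell_j$, extended by $+\infty$ outside $\inte\Pi$.

\begin{lemma}\label{descent}
Let $(f_n)$ and $(g_n)$ be a subprofile and a superprofile on $\Omega$, and let $\Omega_1,\Omega_2\subset\Omega$ be open. Let $(x_n,y_n)\in\Omega_1\times\Omega_2$ be such that $\zeta_n=y_n-x_n\in\inte\Pi$ and $\dist(\zeta_n,\partial\Pi)\to0$. Given $R_n,R_n'\to\infty$, set
\[
\hat f_n=\frac{f_n-f_n(x_n)}{R_n},\qquad\hat g_n=\frac{g_n-g_n(y_n)}{R_n'} .
\]
Assume that, for pairs $(x,y)\in\Omega_1\times\Omega_2$:
\begin{enumerate}
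\item[\rm(D1)] $\hat f_n(x)+\log(1-\hat g_n(y))\le\Phi(y-x)-\Phi(\zeta_n)$ whenever $\hat g_n(y)<1$;
\item[\rm(D2)] the pairs with $y-x\in\Pi$, $\hat f_n(x)\ge-\frac12$ and $\hat g_n(y)\le\frac12$ stay in a compact subset of $\Omega_1\times\Omega_2$.
\end{enumerate}
Then a proper face of $G$ carries a lens. The witnesses of $f_n$ are used only to construct those of the new subprofile.
\end{lemma}

\begin{proof}
\emph{Step 1: the new face.} Assume that $x_n\to x_*$ and $y_n\to y_*$. Let $\mathcal J=\{j:\ell_j(y_*-x_*)=0\}$, and let $G'$ be the corresponding face of $G$. Write $V=V'\oplus V''$ orthogonally, where $V'$ is the space of directions of $G'$. Put
\[
q_n=-\sum_{j\in\mathcal J}\frac{\nabla\ell_j}{\ell_j(\zeta_n)}\in V'',\qquad|v|_n^2=\sum_{j\in\mathcal J}\Big(\frac{\nabla\ell_j\cdot v}{\ell_j(\zeta_n)}\Big)^2 .
\]
The seminorm $|\cdot|_n$ has kernel $V'$. We have $|q_n\cdot v|\le C|v|_n$, and $|u|\le o(1)|u|_n$ on $V''$. For a vertex $w\in G\setminus G'$, the numbers $-\nabla\ell_j\cdot(w_{G'}-w)$, $j\in\mathcal J$, are nonnegative and not all zero. With $w_G$ in place of $w$ they are all positive. Hence
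\begin{equation}\label{q1}
|w_{G'}-w|_n\le q_n\cdot(w_{G'}-w)\to\infty,\qquad|v|_n\le C|q_n||v| .
\end{equation}
Take $y=y_n$, or $x=x_n$, in (D1). Since $\nabla\Phi(\zeta_n)=q_n+O(1)$, the Lipschitz bounds on $f_n$ and $g_n$ give
\begin{equation}\label{q2}
R_n|q_n|\le C\lambda_n,\qquad R_n'|q_n|\le C\lambda_n' .
\end{equation}

\emph{Step 2: tilting.} For $x'\in\Omega_0=V'\cap(\Omega_1-x_*)\cap(\Omega_2-y_*)$ and $u\in V''$ let
\[
\tilde f_n(x',u)=\hat f_n(x_n+x'+u)+q_n\cdot u,\qquad\tilde g_n(x',u)=\hat g_n(y_n+x'+u)+q_n\cdot u .
\]
Identify $(V'',|\cdot|_n)$ isometrically with a fixed Euclidean space, whose norm we denote by $\|\cdot\|$, and pass to limits $\tilde f,\tilde g$. If $\|u\|$, $\|u'\|$ and $|x'-y'|$ are at most a small $\rho$, then
\[
\Phi(\zeta_n+y'-x'+u'-u)-\Phi(\zeta_n)\le q_n\cdot(u'-u)+|u'-u|_n^2+C|x'-y'|+o(1).
\]
Suppose also that $\tilde g_n(y',u')\le-b+o(1)$ with $0\le b\le\frac14$. Since $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$, at the corresponding point we have
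\[
\log(1-\hat g_n)\ge\tfrac b2+q_n\cdot u'-C|u'|_n^2-o(1).
\]
So (D1) gives $\tilde f(x',u)+\frac b2\le C(\|u\|^2+\|u'\|^2+|x'-y'|)$ whenever $\tilde g(y',u')\le-b$. For small $\rho$ the right-hand side is less than $\frac18$. Therefore, for some $K$,
\begin{equation}\label{star}
\tilde f(x',u)-\tilde g(y',u')\le K(\|u\|^2+\|u'\|^2+|x'-y'|)\quad\text{if }\tilde f(x',u)\ge0\ge\tilde g(y',u').
\end{equation}

The set $Z'=\{x'\in\Omega_0:\tilde f(x',0)\ge0\ge\tilde g(x',0)\}$ contains $0$. It is compact, by (D2) applied to recovery sequences. Decrease $\rho$ so that $\rho\le\min\{1,1/(8K)\}$ and the closed $\rho$-neighbourhood of $Z'$ lies in $\Omega_0$. On that neighbourhood, \eqref{star} yields
\begin{equation}\label{above}
\tilde f(x',u),\ -\tilde g(x',u)\le K(\|u\|^2+\dist(x',Z'))\qquad(\|u\|\le\rho).
\end{equation}

\emph{Step 3: the new lens.} On the closure of $\Omega'=\{y\in V':\dist(y,Z')<\rho^2/16\}$ define
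\begin{align*}
f_n'(y)&=R_n\max\{\tilde f_n(x',u)-2K|u|_n^2-2K|x'-y|\},\\
g_n'(y)&=R_n'\min\{\tilde g_n(x',u)+2K|u|_n^2+2K|x'-y|\},
\end{align*}
the extrema being over $\dist(x',Z')\le\rho$ and $|u|_n\le\rho$. Comparison with a point of $Z'$ and \eqref{above} show that, for large $n$, all optimizers satisfy $|u|_n^2+|x'-y|<\rho^2/4$. The functions $f_n'/R_n$ and $g_n'/R_n'$ are $2K$-Lipschitz. They converge to the corresponding extrema $\bar f',\bar g'$ for $\tilde f,\tilde g$.

On $Z'$ we have $\bar f'\ge0\ge\bar g'$. Conversely, let $\bar f'(y)\ge0\ge\bar g'(y)$. Then \eqref{star}, applied to the two optimizers, forces both to equal $(y,0)$, so $y\in Z'$. It only remains to find witnesses.

\emph{Step 4: witnesses.} We treat $f_n'$; the case of $g_n'$ is symmetric. Let $y\in\Omega'$, let $(x',u)$ be a maximizer, and let $(p,x,k)$ be a witness of $f_n$ at $\hat y=x_n+x'+u$. Let $q\in V''$ be the gradient at $u$ of $q_n\cdot u-2K|u|_n^2$, so that $|(q-q_n)\cdot v|\le\frac12|v|_n$. We claim that $(p',x,k)$ is a witness at $y$, where
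\[
p'=p+\delta_nR_nq\in(V')^\perp .
\]
Primes will denote quantities relative to $G'$. By \eqref{q1} and \eqref{q2}, $|p'-p|\le C\delta_n\lambda_n\ll\sigma(p)$, and for vertices $w$ of $W$
\begin{align*}
s'_w(p')&\ge\tfrac12\delta_nR_n\,q_n\cdot(w_{G'}-w)&&\text{if }w\in G\setminus G',\\
s'_w(p')&=(1+o(1))\,s_w(p)\gg\delta_nR_n|q_n|&&\text{if }w\notin G .
\end{align*}
Thus $p'\to\bar p$ and $\sigma'(p')/(\delta_nR_n)\to\infty$. In both cases $\delta_nR_n|(w_{G'}-w)_V|_n\le2s_w'(p')$. By the definition of the seminorms,
\[
|v|_p\le2|v|'_{p'},\qquad|\delta_nv_V|_n\le\frac2{R_n}|v|'_{p'} .
\]
Let $|v|'_{p'}+|l|$ be bounded, write $\delta_nv_V=v'+v''\in V'\oplus V''$, and suppose that $y+v'\in\Omega'$. Then $(x'+v',u+v'')$ is admissible for $f_n'(y+v')$. Therefore
\[
f_n'(y+v')-f_n'(y)\ge f_n(\hat y+\delta_nv_V)-f_n(\hat y)+(p'-p)\cdot v-2KR_n|v''|_n^2 .
\]
The last term is $O(1/R_n)$, so \eqref{witness} for $f_n$ implies \eqref{witness} for $f_n'$.
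\end{proof}

\begin{proposition}\label{nolens}
No face carries a lens.
\end{proposition}

\begin{proof}
Otherwise take a lens on a face $G$ of least dimension. The hypotheses of Lemma \ref{descent} can then never be met. If $G$ is a vertex, Lemma \ref{cell} gives a cell subsolution and a cell supersolution on $\{0\}$, contradicting Lemma \ref{cellcomp}. So $\dim G\ge1$.

Choose $\alpha>0$ and $\Pi=r(G-w_G)$ so small that
\[
\mathcal K=\{(x,y)\in\overline\Omega^2:\ y-x\in\Pi,\ \bar f(x)\ge-\alpha,\ \bar g(y)\le2\alpha\}
\]
is contained in $\Omega^2$. A function on $\overline\Omega$ has only countably many local minimum values, so we may assume that $\alpha$ is not such a value of $\bar g$.

\emph{Step 1: $f_n$ has a plateau at the atomic scale.} For $R\ge1$ maximize
\[
\frac{f_n(x)}R+\log(\alpha-\bar g(y))-\Phi(y-x)\quad\text{over }(x,y)\in\overline\Omega^2,\ \bar g(y)<\alpha .
\]
Comparison with $x=y\in Z$ shows that $f_n(x)\ge-o(\lambda_n)-CR$ at maximizers. We claim that, for some $R$, a subsequence of maximizers $(x_n,y_n)$ converges to a pair $(x_0,y_0)$ with $\zeta_0=y_0-x_0\in\inte\Pi$.

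If not, for $R=j$ choose $n_j$ with $\lambda_{n_j}\ge j^2$ such that all maximizers have $\dist(y-x,\partial\Pi)\le1/j$. Now replace $\bar g$ by $g_m/\lambda'_m$. As $m\to\infty$, the new maximizers approach the old ones. For a large $m=m_j$, a new maximizer $(x_j,y_j)$ thus satisfies
\[
\dist(y_j-x_j,\partial\Pi)\le2/j,\qquad R_j':=\alpha\lambda_m'-g_m(y_j)\ge j,\qquad\bar f(x_j)\ge-o(1).
\]
Lemma \ref{descent} applies to $(f_{n_j})$ and $(g_{m_j})$ with $R_j=j$: condition (D1) is the maximality, and the pairs in (D2) lie in $\mathcal K$. This contradiction proves the claim.

Note that $\bar f(x_0)\ge0$ and $\bar g(y_0)\le\alpha$. Let $Y=\{\bar g\le\bar g(y_0)\}$ and choose $\varrho$ with $B_{3\varrho}(\zeta_0)\subset\Pi$. By the choice of $\alpha$, there are finitely many points of $\{\bar g<\alpha\}$ whose $\varrho$-neighbourhoods cover $Y$. Using them as competitors $y$, we get along the subsequence
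\begin{equation}\label{plateau}
f_n(x)\le f_n(x_n)+C\qquad\text{if }x\in\overline\Omega,\ \dist(x+\zeta_0,Y)\le\varrho .
\end{equation}

\emph{Step 2: a contact in atomic units.} Choose $m=m(n)$ in that subsequence, with $\lambda_m/\lambda_n'\to\infty$. Let $\Pi'=\zeta_0+r'(G-w_G)\subset B_{\varrho/2}(\zeta_0)$ have barrier $\Phi'$, and let $\Omega_2=\{y\in\Omega:\dist(y,Y)<\varrho/2\}$. For a new parameter $R\geq1$, let $(\hat x_n,\hat y_n)$ maximize
\[
\frac{f_m(x)-g_n(y)}R-\Phi'(y-x)\quad\text{over }\overline\Omega\times\overline\Omega_2 .
\]
Comparison with $(x_m,y_0)$ and \eqref{plateau} give
\[
g_n(\hat y_n)\le g_n(y_0)+CR,\qquad f_m(\hat x_n)\ge f_m(x_m)-C\lambda_n'-CR .
\]
Suppose that $R=o(\lambda_n')$. Then, for every fixed $C$, the pairs with
\begin{equation}\label{near}
y-x\in\Pi',\qquad f_m(x)\ge f_m(\hat x_n)-CR,\qquad g_n(y)\le g_n(\hat y_n)+CR
\end{equation}
accumulate only in $\mathcal K\cap(\Omega\times Y)$, a compact subset of $\Omega\times\Omega_2$.

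If $\hat y_n-\hat x_n$ approached $\partial\Pi'$ for every fixed $R$, a diagonal sequence would satisfy the hypotheses of Lemma \ref{descent} with $R_j=R_j'=j$, because $\log(1-t)\le-t$. So, for some $R$ and along a subsequence, $(\hat x_n,\hat y_n)\to(\hat x,\hat y)$ with $\hat y-\hat x\in\inte\Pi'$.

Let $\hat f$ and $\hat g$ be limits of $f_m(\hat x_n+\cdot)-f_m(\hat x_n)$ and $g_n(\hat y_n+\cdot)-g_n(\hat y_n)$ on $\Omega_0=(\Omega-\hat x)\cap(\Omega_2-\hat y)$. Since $\Phi'$ is smooth near $\hat y-\hat x$, there is $\varrho'>0$ such that
\[
\hat f(x)\le\hat g(y)+C|x-y|\qquad\text{if }|x-y|<\varrho' .
\]
In particular $\hat f(0)=\hat g(0)=0$. Let $C_0=2C_1+1$, and let $Z_0$ be the set where $\hat f$ and $\hat g$ are finite and $\hat f-\hat g\ge-C_0$. Recovery sequences for its points satisfy \eqref{near}, so $Z_0\Subset\Omega_0$. In the $\varrho'$-ball around a point of $Z_0$, the function $\hat f$ is bounded above and $\hat g$ is bounded below. By a finite covering we find an open set $\Omega_1$, with $Z_0\Subset\Omega_1\Subset\Omega_0$, such that
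\[
\hat f\le C',\quad\hat g\ge-C'\quad\text{on }\overline\Omega_1,\qquad\hat f-\hat g<-C_0\quad\text{on }\partial\Omega_1 .
\]

\emph{Step 3: conclusion.} By semicontinuity the last inequality holds in a closed neighbourhood of $\partial\Omega_1$, of some width $\varrho''>0$. Apply Lemma \ref{cell} to both profiles, with $M=C'+C_0$ and $\varrho''$, obtaining $f$ and $g$. As $\Lambda\to\infty$, the continuous upper bound in \eqref{fbounds} decreases to $\hat f$, and the lower bound for $g$ increases to $\hat g$. By compactness, $f_a-g_a<-C_0$ in that neighbourhood when $\Lambda$ is large.

The set $O=\{y\in\Omega_1:\max_a(f_a-g_a)>-C_0\}$ is therefore contained in the regions where $f$ is a cell subsolution and $g$ a cell supersolution. Their speeds can be taken of the same sign, with $c'<c_2<c_1<c$. The function $\max_a(f_a-g_a)$ equals $-C_0$ on $\partial O$ and is at least $-2C_1>-C_0$ at $0$. This contradicts Lemma \ref{cellcomp}.
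\end{proof}

\section{Convergence of the motions}
\begin{lemma}\label{contact}
Let $A,B$ be closed subsets of $\RR^d\times[0,T)$ satisfying \eqref{speed}, with $A(0)$ bounded. Suppose that $D(t)=\dist(A(t),B(t))<D(0)$ for some $t$. Then there are $(x_0,t_0)\in A$ and $(y_0,s_0)\in B$ with $t_0,s_0>0$, a vector $\bar p\ne0$, and numbers $c>c'$ and $r,K>0$, such that
\begin{multline}\label{cont}
[\bar p\cdot x-c(t-t_0)]-[\bar p\cdot y-c'(s-s_0)]\\ \le K(|x^\perp|^2+|y^\perp|^2+|t-t_0|^2+|s-s_0|^2)
\end{multline}
whenever $(x_0+x,t)\in A$, $(y_0+y,s)\in B$ and $|x_V-y_V|,|t-t_0|,|s-s_0|\le r$. Here $V$ is the space of directions of the face exposed by $\bar p$.
\end{lemma}

\begin{proof}
The function $D$ is lower semicontinuous, and $D(t)\ge D(s)-2r$ for $0\le t-s<T(r)$. So there are $0<t_*<T'<T$ with $D(t_*)<D(0)$ and $\min_{[0,T']}D>0$. Choose $\eta>0$ with $D(t_*)^2+\eta/(T'-t_*)<D(0)^2$, and put
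\[
m(\zeta)=\min\Big\{|y-x-\zeta|^2+\frac\eta{T'-t}+\frac{(t-s)^2}\mu:\ (x,t)\in A,\ (y,s)\in B,\ t<T',\ s\le T'\Big\}.
\]
For small $\mu>0$ and $\zeta$ in a small open ball about $0$, all minimizers have $0<t,s<T'$ and $y-x-\zeta\ne0$. The function $m$ is semiconcave. Where it is differentiable, $-\nabla m(\zeta)=2(y-x-\zeta)$ for every minimizer.

Among the points of differentiability in the ball, choose $\zeta_0$ so that the face $G$ exposed by $\bar p=-\nabla m(\zeta_0)$ has least dimension. At nearby points of differentiability $-\nabla m$ is close to $\bar p$. It therefore exposes a face contained in $G$, which by minimality is $G$. Thus $\nabla m\perp V$ almost everywhere near $\zeta_0$, and $m(\zeta_0+v)=m(\zeta_0)$ for small $v\in V$.

Let $(x_0,t_0,y_0,s_0)$ be a minimizer for $\zeta_0$. Use $(x_0+x,t,y_0+y,s)$ as a competitor for $m(\zeta_0+y_V-x_V)$ and expand. This gives \eqref{cont} with $c'=2(t_0-s_0)/\mu$ and $c=c'+\eta/(T'-t_0)^2$.
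\end{proof}

\begin{proof}[Proof of Theorem \ref{avoid}]
If the statement fails, apply Lemma \ref{contact}. Let
\[
A'=\{x\in V:(x_0+x,t_0)\in A\},\qquad B'=\{y\in V:(y_0+y,s_0)\in B\}.
\]
The set $Z=A'\cap B'$ is compact and contains $0$. Taking $y\in Z$ and $s=s_0$ in \eqref{cont} gives the hypothesis of Lemma \ref{profile} for $A$. Taking $x\in Z$ and $t=t_0$ gives the symmetric hypothesis for $B$. So $-\dist(\cdot,A')$ and $\dist(\cdot,B')$ are the limits of a subprofile and a superprofile on a neighbourhood of $Z$, with speeds $c>c'$. They form a lens, contradicting Proposition \ref{nolens}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\lambda>0$ let $\mathbf A_\lambda$ be the union of all limit motions of minimizers whose scaled initial sets lie in $o(1)$-neighbourhoods of $\{u_0\ge\lambda\}$. Let $\mathbf B_\lambda$ be the analogous union for complements of minimizers and $\{u_0\le\lambda\}$. The sets $\mathbf A_\lambda$ decrease with $\lambda$, the sets $\mathbf B_\lambda$ increase, and $\mathbf A_\lambda\cup\mathbf B_\lambda$ is the whole space. By a diagonal argument, the relations $(x,t)\in\mathbf A_\lambda$ and $(x,t)\in\mathbf B_\lambda$ are closed in $(x,t,\lambda)$. By Theorem \ref{avoid}, $\mathbf A_\lambda\cap\mathbf B_{\lambda'}=\emptyset$ for $\lambda'<\lambda$.

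Define $u(x,t)=\sup\{\lambda:(x,t)\in\mathbf A_\lambda\}$, with $\sup\emptyset=0$. The properties just listed give
\[
\{u\ge\lambda\}=\mathbf A_\lambda,\qquad\{u\le\lambda\}=\mathbf B_\lambda .
\]
These sets are closed, so $u$ is continuous. By Lemma \ref{structure}c, $u(\cdot,0)=u_0$ and $u(\cdot,t)$ has compact support. A compact subset of $\{u>\lambda\}$ misses $\mathbf B_\lambda$, and a compact subset of $\{u<\lambda\}$ misses $\mathbf A_\lambda$. This is the asserted convergence, which in turn determines $u$.

It also shows that the sets $I^\e_{\lfloor t/\tau\rfloor}$ are admissible initial data for $u(\cdot,t)$ at level $\lambda$, which gives the semigroup property. Monotonicity and invariance under changes of level follow from the definition of $\mathbf A_\lambda$. So does translation invariance, since $\delta\ZZ^d$ becomes dense.
\end{proof}

\section{The velocity of a side}
Let $d=2$, let $G$ be the side of $W$ with unit normal $\bar p=p_j$, and let $\nu$ be a unit vector in $V$. The energy of a pair of opposite steps in the cluster $\mathcal C$ is $\beta_{\mathcal C}=\varphi_{\mathcal C}(\nu)+\varphi_{\mathcal C}(-\nu)$. For $L>0$ and $\chi\in H(\bar p)$, let $\mathcal M_L\chi$ be the largest minimizer over $h\in H(\bar p)$ of
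\begin{equation}\label{finite}
\frac1L\sum_{\mathcal C}\beta_{\mathcal C}h_{\mathcal C}+\sum_a\int_0^{h_a}\Theta_a(\chi,t)\,dt .
\end{equation}
It exists because \eqref{finite} is a coercive sum of convex functions of single components, and $H(\bar p)$ is closed under $\vee$ and $\wedge$. For the same reason $\mathcal M_L\chi$ is nondecreasing in $\chi$ and in $L$. The signs of $\Theta$ show that $\mathcal M_L\chi\le\chi$, with equality for large $L$.

The map $\mathcal M_L$ commutes with the addition of constants, so it is nonexpansive in the maximum norm. Brouwer's theorem on the compact convex set $H(\bar p)/\RR$ gives $\chi^L$ and a number $\omega_j(L)$ with $\mathcal M_L\chi^L=\chi^L-\omega_j(L)$. Consequently
\begin{equation}\label{omega}
\omega_j(L)=-\lim_{k\to\infty}\frac1k(\mathcal M_L^k\chi)_a\qquad\text{for all }\chi\in H(\bar p),\ a\in\AAA .
\end{equation}
The function $\omega_j$ is nonnegative and nonincreasing, and it vanishes for large $L$.

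\begin{proof}[Proof of Theorem \ref{plane}]
a. Let $A$ be a limit motion with $A(0)\subset\inte Q(0)$, and put
\[
m(t)=\sup\{p_j\cdot x-r_j(t):x\in A(t),\ 1\le j\le N\}.
\]
Suppose that $m\ge0$ at a first time $t_*$. By \eqref{speed}, $m$ has no upward jumps, so $m(t_*)=0$. Choose $T'-t_*>0$ small, and then $\eta>0$ small. The function $m(t)-\eta/(T'-t)$ attains its maximum on $[0,T')$ at a time $t_0$ close to $t_*$, with $m(t_0)$ close to $0$.

For the maximizing $j$ and $x_0$, Lemma \ref{profile} applies with $\bar p=p_j$, $Z=A'$ and $c=r_j'(t_0)+\eta/(T'-t_0)^2$. The set $A'$ lies in a segment of length close to $L_j(t_*)$. By hypothesis we can thus choose $L>\operatorname{diam}A'$ with $c>-\omega_j(L)$.

Apply Lemma \ref{cell} at maximum points of $f_n$, with $M=C_1+2$. Here $\hat f\le0$, and $\hat f=-\infty$ outside a translate of $A'$. For large $\Lambda$, the set $\{\max_af_a\ge-C_1-1\}$ is compact in $O$ and lies in an interval of length $L$. Let $\chi\in H(\bar p)$ be the componentwise maximum of $f$. Test \eqref{sub} with constants $h\in H(\bar p)$ such that $\chi-1\le h\le\chi$. Since $J(f\vee h)\ge\sum\beta_{\mathcal C}(\chi_{\mathcal C}-h_{\mathcal C})$, we get for all $c_1<c$
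\[
-\sum_{\mathcal C}\beta_{\mathcal C}(\chi_{\mathcal C}-h_{\mathcal C})\ge\sum_a\int_O\int_{h_a\wedge f_a}^{f_a}\Theta_a(f,t+c_1)\,dt\,dy .
\]
If $c_1>0$, the choice $h=\chi-\min\{c_1,1\}$ makes the right-hand side positive. Hence $c\le0$, and the right-hand side is at least $L\sum_a\int_{h_a}^{\chi_a}\Theta_a(\chi,t+c_1)\,dt$. By convexity, $\chi$ minimizes \eqref{finite} with datum $\chi-c_1$ among all $h\le\chi$. So $\mathcal M_L(\chi-c_1)\ge\chi$, and iteration gives $c_1\le-\omega_j(L)$. Letting $c_1\to c$ yields a contradiction.

b. First note that a superprofile on a vertex cannot have negative speed. Otherwise Lemma \ref{cell} gives a cell supersolution $g$ on $\{0\}$ with speed $c_2<0$, and its inequality fails for $h=g-c_2$.

Let $B$ be a limit motion with $B(0)\cap Q(0)=\emptyset$, and suppose that $B$ meets $A=\{(x,t):x\in Q(t)\}$. Apply Lemma \ref{contact} and normalize $|\bar p|=1$. Taking $y=0$ and $s=s_0$ in \eqref{cont} shows that $x_0$ maximizes $\bar p\cdot x$ on $Q(t_0)$, and that $c$ is the time derivative of this maximum. Thus $c'<c<0$. Define $A',B',Z$ as in the proof of Theorem \ref{avoid}. Lemma \ref{profile} gives a superprofile with limit $\dist(\cdot,B')$ near $Z$. So $G$ is a side and $\bar p=p_j$ for some $j$. The set $A'$ is a segment of length $L=L_j(t_0)$, and $c=r_j'(t_0)<-\omega_j(L)$.

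Now repeat Step 2 of the proof of Proposition \ref{nolens} with $f_m=-m\dist(\cdot,A')$, $\zeta_0=0$ and $x_m=y_0=0$. The bound \eqref{plateau} is trivial. The functions $f_m$ have no witnesses, but Lemma \ref{descent} would still produce a superprofile on a vertex, which has been excluded. At the resulting interior contact we have $\hat x_n\in A'$, since $f_m$ has slope $m$ elsewhere. So $\hat f$ equals $0$ on $A''=A'-\hat x$ and $-\infty$ outside. In Step 3 we use
\[
f=\chi^L-\Lambda\dist(\cdot,A''),\qquad\max_a\chi_a^L=0,
\]
enlarging $C_1$ beforehand if necessary. That step gives a contradiction once we check that $f$ is a cell subsolution with speed $-\omega$, where $\omega=\omega_j(L)$.

Given a test function $h$, extend $h'=f\wedge h$ by $f$, and let $\chi'\le\chi^L$ be its componentwise maximum. Then
\begin{align*}
J(h)-J(f\vee h)=J(h')-J(f)&\ge-\sum_{\mathcal C}\beta_{\mathcal C}(\chi^L_{\mathcal C}-\chi'_{\mathcal C})\\
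&\ge L\sum_a\int_{\chi_a'}^{\chi_a^L}\Theta_a(\chi^L,t-\omega)\,dt ,
\end{align*}
where the last inequality holds because $\mathcal M_L(\chi^L+\omega)=\chi^L$. The last expression bounds the right-hand side of \eqref{sub} from above. Indeed, the integrand there is negative, and on $A''$ we have $f=\chi^L$ and $h'\le\chi'$.
\end{proof}

\begin{remark}[the homogeneous lattice]
For nearest neighbours on $\ZZ^2$ with coefficient $\beta$ and the $\ell^\infty$-norm there is a single cluster, with $\beta_{\mathcal C}=2\beta$. One finds $\omega_j(L)=\lceil2\beta/L\rceil-1$. Away from the jumps the velocity is therefore $\gamma^{-1}\lfloor2\beta\gamma/L\rfloor$, the law of \cite{BGN}.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AT} F. Almgren and J.E. Taylor, Flat flow is motion by crystalline curvature for curves with crystalline energies, \emph{J. Differential Geom.} 42 (1995), 1--22.
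\bibitem{ATW} F. Almgren, J.E. Taylor and L. Wang, Curvature-driven flows: a variational approach, \emph{SIAM J. Control Optim.} 31 (1993), 387--438.
\bibitem{B} A. Braides, \emph{Local Minimization, Variational Evolution and $\Gamma$-convergence}, Springer, 2014.
\bibitem{BGN} A. Braides, M.S. Gelli and M. Novaga, Motion and pinning of discrete interfaces, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 469--498.
\bibitem{BSc} A. Braides and G. Scilla, Motion of discrete interfaces in periodic media, \emph{Interfaces Free Bound.} 15 (2013), 451--476.
\bibitem{BS} A. Braides and M. Solci, Motion of discrete interfaces through mushy layers, arXiv:1506.04062.
\bibitem{Book} A. Braides and M. Solci, \emph{Geometric Flows on Planar Lattices}, Birkh\"auser, 2021.
\bibitem{CDM} A. Chambolle, D. De Gennaro and M. Morini, Discrete-to-continuum crystalline curvature flows, \emph{Anal. PDE} 19 (2026), 783--822.
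\bibitem{CK} A. Chambolle and L. Kreutz, Crystallinity of the homogenized energy density of periodic lattice systems, arXiv:2106.08111.
\bibitem{CMNP} A. Chambolle, M. Morini, M. Novaga and M. Ponsiglione, Existence and uniqueness for anisotropic and crystalline mean curvature flows, arXiv:1702.03094.
\bibitem{DM} G. Dal Maso, \emph{An Introduction to $\Gamma$-convergence}, Birkh\"auser, 1993.
\bibitem{GG} M.-H. Giga and Y. Giga, Evolving graphs by singular weighted curvature, \emph{Arch. Ration. Mech. Anal.} 141 (1998), 117--198.
\bibitem{GP1} Y. Giga and N. Po\v z\'ar, A level set crystalline mean curvature flow of surfaces, arXiv:1601.01802.
\bibitem{GP2} Y. Giga and N. Po\v z\'ar, Approximation of general facets by regular facets with respect to anisotropic total variation energies and its application to the crystalline mean curvature flow, arXiv:1702.05220.
\bibitem{GT} A.J. Goldman and A.W. Tucker, Theory of linear programming, in \emph{Linear Inequalities and Related Systems}, Princeton University Press, 1956, 53--97.
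\bibitem{NN} Yu. Nesterov and A. Nemirovskii, \emph{Interior-Point Polynomial Algorithms in Convex Programming}, SIAM, 1994.
\bibitem{Ruf} M. Ruf, Motion of discrete interfaces in low-contrast random environments, arXiv:1702.02503.
\bibitem{Sc1} G. Scilla, Motion of discrete interfaces in low-contrast periodic media, arXiv:1407.6947.
\bibitem{Sc2} G. Scilla, Motion of discrete interfaces on the triangular lattice, arXiv:1807.00195.
\end{thebibliography}

\end{document}
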